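\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title[Vanishing below the rank]{Weight subcomplexes and vanishing of
cohomology below the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov conjectured that the $L^p$--cohomology of a symmetric space of
noncompact type vanishes in all degrees below the rank and is Hausdorff
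in the degree equal to the rank. We prove this for all such spaces and
all $1\le p<\infty$. The proof uses weights to single out a subcomplex
which carries all the cohomology. For each $p$, it gives an explicit
interval of degrees outside of which the cohomology is zero.

The same method applies to Banach representations. We show that a
simple Lie group of real rank $r\ge2$ and its cocompact lattices have
no cohomology in degrees less than $r$ with coefficients in a uniformly
bounded representation on a super--reflexive space without invariant
vectors.
\end{abstract}

\maketitle

\section{Introduction}\label{1}
The $L^p$--cohomology of a symmetric space $X=G/K$ of noncompact type
is one of its basic large scale invariants. It depends on $p$ in a
complicated way. Gromov \cite[Section 8]{Gr} conjectured that one
feature does not depend on $p$: if $X$ has rank $r$, then the
cohomology should vanish in degrees less than $r$ and be Hausdorff in
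degree $r$.

For $p=2$ this is known from harmonic analysis, see \cite{Bo}. For
general $p$, degree one is treated in \cite{Pa1,CT}. Bourdon and R\'emy
proved vanishing in certain ranges of degrees and exponents \cite{BR1}.
They also showed that for large $p$ the cohomology is nonzero in degree
$r$ and zero in higher degrees \cite{BR2}. L\'opez Neumann \cite{LN}
proved vanishing in degree two for most groups of rank at least three.

Gromov's conjecture concerns the representation of $G$ on $L^p(G)$, and
it is part of a larger problem. For simple $G$, the continuous
cohomology of unitary representations without invariant vectors
vanishes below the rank, see \cite{Zu,BW,BS1}. Bader, Furman, Gelander
and Monod \cite{BFGM} conjectured that in degree one this remains true
for isometric representations on super--reflexive Banach spaces. This
was proved by Oppenheim \cite{Op} and by de Laat and de la Salle
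\cite{LS}. Bader and Sauer \cite{BS2} proposed the corresponding
statement for all degrees below the rank. We refer to their article for
recent progress, in particular on coefficients in $L^p$--spaces. To our
knowledge, the super--reflexive case has been open in degrees greater
than one.

The standard way to prove vanishing, due to Pansu \cite{Pa2}, is to
integrate along a flow which contracts all forms of the relevant
degrees. In higher rank such a flow usually does not exist. We get
around this using an idea from the work of \v Cap and Sou\v cek
\cite{CS} on curved BGG sequences. They observed that curvature can
move weights only within a certain cone. Comparing this cone with the
Hasse graph, they found parts of the sequence which are complexes in
their own right. In our setting, the action on the coefficients moves
weights only within the cone spanned by the positive roots. So each
proper face of that cone defines a quotient complex, and each of these
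can be contracted using a flow of its own. What remains is the
subcomplex defined by the interior of the cone, and the Hasse graph has
no vertices of length less than $r$ there. The general criterion is
Theorem \ref{3.1}. Working with distribution vectors makes the
derivatives in the differential harmless.

The first application is Theorem \ref{3.3}. It proves Gromov's
conjecture for all symmetric spaces of noncompact type and all
$1\le p<\infty$. More precisely, it gives integers $k(p)\ge r$ and
$\ell(p)$, read off from the Hasse graph, such that the
$L^p$--cohomology is concentrated in degrees $k(p),\dots,\ell(p)+r$.

In the last section we turn to general coefficients. We prove vanishing
below the rank for all uniformly bounded Banach representations whose
smooth matrix coefficients decay uniformly. Combined with the degree
one result of \cite{LS}, this settles the super--reflexive problem for
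simple Lie groups and their cocompact lattices, see Theorem \ref{4.4}.
Non--uniform lattices and non--Archimedean groups are not treated here.

Two further ingredients have well known precedents. Filtering forms on
a nilpotent group by weights goes back to Rumin \cite{Ru}. The
reduction to proper parabolic subalgebras in \ref{4.2} is an
infinitesimal version of the use of the Tits building for $p$--adic
groups \cite[Chapter X]{BW} and in bounded cohomology \cite{Mo}.

\section{Background}\label{2}
We collect the facts on weights, distribution vectors and homotopy
operators that will be needed. General references are \cite{BW,Gu}.

\subsection{Weights and Kostant's theorem}\label{2.1}
Throughout, $G$ is a connected semisimple Lie group with finite center
and real rank $r\ge1$, and $G=KAN$ is an Iwasawa decomposition. Let
$\fm$ be the centralizer of $\fa$ in $\fk$ and let $\bar\fn$ be the sum
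of the negative restricted root spaces. Then
$\fb:=\fm\oplus\fa\oplus\fn$ is a minimal parabolic subalgebra and
$\fg=\bar\fn\oplus\fb$.

Let $\alpha_1,\dots,\alpha_r$ be the simple restricted roots and let
$H_1,\dots,H_r$ be the dual basis of $\fa$. For $\mu\in\fa^*$ put
$\mu_i:=\mu(H_i)$. We write $\mu\le\nu$ if $\mu_i\le\nu_i$ for all $i$,
and we call $\{i:\mu_i\neq0\}$ the \textit{support} of $\mu$. The sum
of the positive restricted roots, with multiplicities, is denoted by
$2\rho$. Note that $\rho_i>0$ for all $i$.

An element of $\La^*\fn^*$ has \textit{weight} $\mu$ if $\fa$ acts on
it by $-\mu$. An element of $\La^*\bar\fn^*$ has weight $\mu$ if $\fa$
acts on it by $\mu$. So in both cases weights are sums of positive
roots. The differential $d_0$ which computes Lie algebra cohomology
with trivial coefficients preserves weights, and we write
$H^j(\fn)_\mu$ for the part of weight $\mu$. The Cartan involution
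identifies $H^j(\bar\fn)_\mu$ with $H^j(\fn)_\mu$.

Choose a Cartan subalgebra of $\fg^{\mathbb C}$ containing $\fa$ and a
compatible positive system, with half sum $\delta$. Each simple root
then restricts to zero or to one of the $\alpha_i$. Kostant's theorem
\cite{Ko}, applied to $\fb^{\mathbb C}$, says that the weights of
$H^j(\fn)$ are the restrictions
$$
(\delta-w\delta)|_{\fa},
$$
where $w$ runs through the elements of length $j$ in the Hasse graph of
$\fb^{\mathbb C}$. This graph is a subset of the Weyl group of
$\fg^{\mathbb C}$.

\subsection{Distribution vectors}\label{2.2}
Let $\pi$ be a strongly continuous representation of a connected Lie
group $L$ on a Banach space $V$, and let $V^\infty$ be the Fr\'echet
space of smooth vectors. We view test functions as measures, and
elements of the enveloping algebra $\mathcal U(\fl)$ as distributions
supported at the identity. Let $\mathcal U_m$ be the space of elements
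of order at most $m$. Define $V_m$ to be the quotient of
$\mathcal U_m\otimes V$ by the closed subspace of those
$\sum u_i\otimes v_i$ for which $\sum\pi(\psi*u_i)v_i=0$ for all
$\psi\in C_c^\infty(L)$. We write its elements as $\sum u_iv_i$.

This gives Banach spaces with continuous inclusions
$V=V_0\subset V_1\subset\cdots$, whose union we denote by $W$. The group
acts strongly continuously on each $V_m$ by
$\pi(g)(uv)=(\Ad_gu)\pi(g)v$. Elements of $\fl$ map $V_m$ boundedly to
$V_{m+1}$, and $\pi(\psi)$ maps $V_m$ continuously to $V^\infty$. For
$Y\in\fl$ we have
\begin{equation}\label{int}
\pi(\exp Y)-\id=Y\int_0^1\pi(\exp tY)\,dt
\end{equation}
on $W$, as one sees by applying $\pi(\psi)$ to both sides.

Let $Q\subset L$ be a closed connected subgroup. We write
$C(\fq):=\La^*\fq^*\otimes W$ for the standard complex. In terms of a
basis $Y_b$ of $\fq$ and the dual basis $\xi^b$, its differential is
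\begin{equation}\label{diff}
d(\theta\otimes v)=d\theta\otimes v+\textstyle\sum_b\xi^b\wedge\theta\otimes Y_bv.
\end{equation}
The action $R:=\Ad^*\otimes\pi$ of $Q$ commutes with $d$. Cartan's
formula gives
\begin{equation}\label{cartan}
R(\exp Y)-\id=dh_Y+h_Yd,\qquad h_Y:=\int_0^1i_YR(\exp tY)\,dt.
\end{equation}
Let $\ph\in C_c^\infty(Q)$ have integral one and support in an
exponential chart. Averaging \eqref{cartan} we get
\begin{equation}\label{smooth}
R(\ph)-\id=dh_\ph+h_\ph d.
\end{equation}
The operators $h_Y$ and $h_\ph$ act continuously on each
$\La^*\fq^*\otimes V_m$ and on $\La^*\fq^*\otimes V^\infty$.

\subsection{Split complexes}\label{2.3}
All our complexes have the form $C=E\otimes W$ for a finite dimensional
graded space $E$, and $d$ maps $C_m:=E\otimes V_m$ boundedly to
$C_{m+1}$. Let $k$ be a positive integer or $\infty$. We call $C$
\textit{$k$--split} if for every $m\ge1$ there are an integer $m'$ and a
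bounded operator $h:C_m\to C_{m'}$ of degree $-1$ such that
$$
dh\om+hd\om=\om\qquad\text{for all $\om\in C_{m-1}$ of degree less than $k$.}
$$
We refer to $h$ as a \textit{homotopy of level $m$}. A complex which is
$\infty$--split is called \textit{contractible}.

\begin{lem*}
Suppose that $E=E'\oplus E''$ and that $C':=E'\otimes W$ is a
subcomplex. Let $C''=E''\otimes W$ be the quotient complex.

\noindent
(1) If $C'$ and $C''$ are $k$--split, then so is $C$.

\noindent
(2) If $C$ and $C''$ are contractible, then so is $C'$.
\end{lem*}
\begin{proof}
Write $d=d'+d''+\tau$ with $\tau:C''\to C'$, so that
$d'\tau=-\tau d''$. Operators defined on one summand are extended by
zero to the other.

(1) Choose a homotopy $h''$ of level $m$ for $C''$, with values in
$C''_{m''}$, where $m''\ge m$. Then choose a homotopy $h'$ of level
$m''+2$ for $C'$, and put $h:=h'+h''-h'\tau h''$. The required identity
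is clear on $C'$. For $\om\in C''_{m-1}$ of degree less than $k$ we get
$$
(dh+hd)\om=\om+(\id-d'h')\tau h''\om+h'\tau\om-h'\tau h''d''\om .
$$
The second term equals $h'd'\tau h''\om=-h'\tau d''h''\om$. Hence the
last three terms add up to $h'\tau(\id-d''h''-h''d'')\om=0$.

(2) Choose a homotopy $h:C_m\to C_{m'}$ for $C$, and then a homotopy
$h''$ of level $m'+1$ for $C''$. The map
$P(\om'+\om''):=\om'-\tau h''\om''$ is the identity on $C'$ and
satisfies $Pd=d'P$ on $C_{m'}$. So $Ph$ is a homotopy for $C'$.
\end{proof}

We will mostly use (1) for finite filtrations coming from filtrations
of $E$: if all graded pieces are $k$--split, then so is the complex.

\subsection{Passing to cohomology}\label{2.4}
The derivatives lost by a homotopy can be regained by smoothing. We
write $H^*_c$ for continuous group cohomology.

\begin{prop*}
Suppose that $C(\fl)$ is $k$--split.

\noindent
(1) There is an operator $\tilde h$ of degree $-1$, continuous both on
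$\La^*\fl^*\otimes V$ and on $\La^*\fl^*\otimes V^\infty$, such that
$\om=d\tilde h\om+\tilde hd\om$ whenever $\om$ has degree less than $k$
and $\om$ and $d\om$ have coefficients in $V$.

\noindent
(2) If $L=G$, then $H^j_c(G,V)=0$ for $j<k$, and $H^k_c(G,V)$ is
Hausdorff.
\end{prop*}
\begin{proof}
(1) Take a homotopy $h$ of level one, apply \eqref{smooth} with $Q=L$,
and put $\tilde h:=R(\ph)h-h_\ph$. Since $R(\ph)$ has values in
$\La^*\fl^*\otimes V^\infty$, this has the claimed properties.

(2) By (1), $H^j(\fg,V^\infty)=0$ for $j<k$. Moreover, an element $\om$
of degree $k$ is exact if and only if $\om=d\tilde h\om$. This is a
closed condition, so $H^k(\fg,V^\infty)$ is Hausdorff.

By van Est's theorem, $H^*_c(G,V)\cong H^*(\fg,\fk,V^\infty)$ as
topological vector spaces, see \cite{Bl,Gu}. Since $K$ is compact and
connected, the Hochschild--Serre spectral sequence \cite{HS} of the
pair $(\fg,\fk)$ has the form
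$$
E_2^{a,b}=H^a(\fg,\fk,V^\infty)\otimes H^b(\fk)\ \Longrightarrow\ H^{a+b}(\fg,V^\infty).
$$
If the relative cohomology vanishes in degrees less than $j$, then no
nonzero differential ends in $E^{j,0}$. So the natural continuous map
$H^j(\fg,\fk,V^\infty)\to H^j(\fg,V^\infty)$ is injective. Both claims
now follow by induction on $j\le k$.
\end{proof}

\section{Subcomplexes}\label{3}

\subsection{The weight criterion}\label{3.1}
We consider two situations at once. In the first, $L$ is the solvable
group $S:=NA$, and we put $\fu=\fn$ and $\fc=\fa$. In the second,
$L=G$, and we put $\fu=\bar\fn$ and $\fc=\fb$. In both cases
$\fl=\fu\oplus\fc$ is a sum of two subalgebras. For any Banach
representation of $L$, the complex $C=C(\fl)$ is the direct sum of the
spaces
$$
C^\mu:=(\La^*\fu^*)_\mu\otimes\La^*\fc^*\otimes W .
$$
Note that the weight only refers to the first factor. We call
$\Sigma\subset\fa^*$ an \textit{upper set} if $\mu\in\Sigma$ and
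$\mu\le\nu$ imply $\nu\in\Sigma$.

\begin{thm*}
For any upper set $\Sigma$, the sum
$C^\Sigma:=\oplus_{\mu\in\Sigma}C^\mu$ is a subcomplex of $C$. Suppose
that $C/C^\Sigma$ is contractible, and that $H^j(\fn)_\mu=0$ for all
$\mu\in\Sigma$ and all $j<k$. Then $C$ is $k$--split.
\end{thm*}
\begin{proof}
We claim that $d$ is the sum of $d_0\otimes\id\otimes\id$ and terms of
two types. Terms of the first type map $C^\mu$ to $C^\nu$ with
$\nu\ge\mu$ and $\nu\ne\mu$. Terms of the second type preserve the
weight and raise the degree in $\La^*\fc^*$.

In the sum in \eqref{diff}, the terms with $\xi^b\in\fu^*$ are of the
first type and those with $\xi^b\in\fc^*$ are of the second type. The
differential on $\La^*\fl^*$ is a derivation, so it suffices to look at
$d\xi=-\xi([\ ,\ ])$ for $\xi\in\fl^*$. For $\xi\in\fc^*$, the
component of $d\xi$ in $\La^2\fc^*$ is of the second type, and the rest
has nonzero weight. Now let $\xi\in\fu^*$ have weight $\alpha$. The
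component of $d\xi$ in $\La^2\fu^*$ is $d_0\xi$, and the one in
$\La^2\fc^*$ vanishes. The mixed component pairs $\fu$ with elements of
$\fc$ on which $\fa$ acts by some $\gamma$. In the first situation
$\gamma=0$ and the weight is $\alpha$. In the second, $\gamma\ge0$ and
the weight is $\alpha+\gamma$. This proves the claim, and in particular
$C^\Sigma$ is a subcomplex.

Filter $C^\Sigma$ first by $\sum_i\mu_i$ and then by the degree in
$\La^*\fc^*$. By the claim, the graded pieces are sums of complexes
$(\La^*\fu^*)_\mu\otimes\La^l\fc^*\otimes W$ with $\mu\in\Sigma$ and
differential $d_0\otimes\id\otimes\id$. The finite dimensional complex
$(\La^*\fu^*)_\mu$ is exact in degrees less than $k$, so it has a
homotopy in these degrees. Hence each graded piece is $k$--split. Part
(1) of Lemma \ref{2.3} shows that $C^\Sigma$, and then $C$, is
$k$--split.
\end{proof}

\subsection{The Hasse graph and the rank}\label{3.2}
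The rank enters through the following property of Kostant's weights.

\begin{lem*}
If $H^j(\fn)_\mu\ne0$, then the support of $\mu$ has at most $j$
elements. In particular, if $\mu_i>0$ for all $i$, then $j\ge r$.
\end{lem*}
\begin{proof}
By \ref{2.1}, $\mu=(\delta-w\delta)|_\fa$, where $w$ is a product of
$j$ simple reflections. Each of them changes a weight by a multiple of
one simple root. So $\delta-w\delta$ is a linear combination of at most
$j$ simple roots, and each of these restricts to zero or to some
$\alpha_i$.
\end{proof}

\subsection{$L^p$--cohomology of symmetric spaces}\label{3.3}
Let $X=G/K$ and $1\le p<\infty$. The $L^p$--cohomology $L^pH^*(X)$ is
the cohomology of the complex of those $L^p$--forms on $X$ whose
distributional exterior derivative is in $L^p$. No closure is taken in
forming the quotient. We define
\begin{align*}
k(p)&:=\min\{j: H^j(\fn)_\mu\neq0\text{ for some }\mu\ge 2\rho/p\},\\
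\ell(p)&:=\max\{j: H^j(\fn)_\mu\neq0\text{ for some }\mu\le 2\rho/p\}.
\end{align*}
Both sets are nonempty, since $2\rho$ occurs in the top degree and $0$
occurs in degree zero. By Lemma \ref{3.2} we have $k(p)\ge r$.

\begin{thm*}
Let $X$ be a symmetric space of noncompact type and rank $r$, and let
$1\le p<\infty$.

\noindent
(1) $L^pH^j(X)=0$ for $j<k(p)$, and $L^pH^{k(p)}(X)$ is Hausdorff. In
particular, $L^pH^j(X)=0$ for $j<r$, and $L^pH^r(X)$ is Hausdorff.

\noindent
(2) $L^pH^j(X)=0$ for $j>\ell(p)+r$.
\end{thm*}
\begin{proof}
The space $X$ is isometric to $S=NA$ with a left invariant metric. Let
$V=L^p(S)$, formed with left Haar measure, and let $\pi$ be the action
by right translations. Then $V_m$ consists of the sums of left
invariant derivatives of order at most $m$ of $L^p$--functions. A left
invariant coframe identifies $L^p$--forms with $\La^*\fs^*\otimes V$,
and the exterior derivative with \eqref{diff}. Left Haar measure is
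$e^{-2\rho(\log a)}dn\,da$, so
\begin{equation}\label{norm}
\|\pi(\exp H)f\|_p=e^{2\rho(H)/p}\|f\|_p\qquad\text{for }H\in\fa .
\end{equation}
We use a basis of $\mathcal U(\fs)$ consisting of monomials in the
$H_i$ and in root vectors. For $t\ge0$, the map $\Ad(\exp(-tH_i))$
multiplies each such monomial by a number in $(0,1]$.

(1) We apply Theorem \ref{3.1} to $\Sigma:=\{\mu:\mu\ge2\rho/p\}$ and
$k=k(p)$. The condition on $H^*(\fn)$ holds by definition. Filtering
$C/C^\Sigma$ by $\sum_i\mu_i$, it remains to contract each $C^\mu$ with
$\mu\notin\Sigma$, endowed with the weight preserving part of $d$.
Since $R(\exp H)$ and $i_H$ preserve weights for $H\in\fa$, formula
\eqref{cartan} holds on this complex.

Choose $i$ such that $\mu_i<2\rho_i/p$. By \eqref{norm} and the remark
on monomials, the norm of $\pi(\exp(-tH_i))$ on $V_m$ is
$O(e^{-2t\rho_i/p})$ as $t\to\infty$. On forms of weight $\mu$, the
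coadjoint action of $\exp(-tH_i)$ is multiplication by $e^{t\mu_i}$.
Hence the norm of $R(\exp(-tH_i))$ on $C^\mu_m$ decays exponentially.
So
$$
h:=\int_0^\infty i_{H_i}R(\exp(-tH_i))\,dt
$$
is bounded on $C^\mu_m$ for each $m$, and \eqref{cartan} gives
$dh+hd=\id$.

Thus $C(\fs)$ is $k(p)$--split, and Proposition \ref{2.4} provides an
operator $\tilde h$ which is bounded on $L^p$--forms. A closed
$L^p$--form $\om$ of degree less than $k(p)$ equals $d\tilde h\om$. An
$L^p$--form $\om$ of degree $k(p)$ has a primitive in $L^p$ if and only
if $\om=d\tilde h\om$, and this is a closed condition.

(2) By \eqref{smooth}, each class has a representative in
$\La^*\fs^*\otimes V^\infty$. So it suffices to show that this complex
is exact in degrees greater than $\ell(p)+r$. We filter it by
$\sum_i\mu_i$ as before and consider the piece of weight $\mu$.

Suppose that $\mu_i>2\rho_i/p$ for some $i$. For a monomial $u$ we have
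$$
u\,\pi(\exp tH_i)f=\pi(\exp tH_i)\big(\Ad(\exp(-tH_i))u\big)f .
$$
So $R(\exp tH_i)$ is $O(e^{t(2\rho_i/p-\mu_i)})$ in each Sobolev norm,
and the operator $-\int_0^\infty i_{H_i}R(\exp tH_i)\,dt$ contracts the
piece. Otherwise $\mu\le2\rho/p$, so $H^j(\fn)_\mu=0$ for $j>\ell(p)$.
Filtering by the degree in $\La^*\fa^*$, which is at most $r$, we see
that the piece is exact in degrees greater than $\ell(p)+r$.
\end{proof}

\subsection*{Remark}
(1) If $p>2\rho_i$ for all $i$, then $\ell(p)=0$, so the cohomology is
concentrated in degree $r$. It is nonzero there for large $p$ by
\cite{BR2}. Hence the rank is the best bound that is independent of
$p$. We do not claim that $L^pH^{k(p)}(X)\neq0$ for every $p$.

(2) For real hyperbolic $n$--space, $H^j(\fn)$ has weight $j\alpha_1$
and $2\rho=(n-1)\alpha_1$. The Theorem leaves the degrees $j$ with
$\frac{n-1}p\le j\le\frac{n-1}p+1$, in accordance with \cite{Pa2}. For
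$G=SL(3,\mathbb R)$ the weights $(\mu_1,\mu_2)$ in degrees $0,1,2,3$ are
$$
(0,0);\qquad(1,0),\ (0,1);\qquad(2,1),\ (1,2);\qquad(2,2)=2\rho .
$$
So only degree two can occur for $p>2$, and only degree three for
$1<p<2$.

\section{Banach representations}\label{4}
For a general representation of $G$ there is no analog of \eqref{norm}.
We use the second situation of \ref{3.1} instead, and obtain the
contraction from decay of matrix coefficients. All representations are
assumed to be strongly continuous.

\subsection{Parabolic subalgebras}\label{4.1}
We say that a uniformly bounded representation $\pi$ of $G$ on a Banach
space $V$ \textit{has decay} if
$$
\lim_{t\to\infty}\|\pi(\psi)\pi(\exp tH)\pi(\psi')\|=0
$$
for all $\psi,\psi'\in C_c^\infty(G)$ and all nonzero $H\in\fa$ with
$\alpha_i(H)\ge0$ for all $i$. Here $\|\ \|$ is the operator norm on
$V$. For $I\subset\{1,\dots,r\}$ let $\fq_I$ be the sum of $\fb$ and
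the negative root spaces whose roots have support in $I$.

\begin{prop*}
If $\pi$ has decay and $I\neq\{1,\dots,r\}$, then $C(\fq_I)$ is
contractible.
\end{prop*}
\begin{proof}
Let $Q$ be the connected subgroup with Lie algebra $\fq:=\fq_I$. Put
$H:=\sum_{i\notin I}H_i$ and $a_t:=\exp tH$. Then
$\fg=\mathfrak v\oplus\fq$, where the eigenvalues of
$\operatorname{ad}H$ are $\ge0$ on $\fq$ and $\le-1$ on the nilpotent
subalgebra $\mathfrak v$. We first claim that for $m\ge1$ and
$\ph\in C_c^\infty(Q)$,
\begin{equation}\label{small}
\lim_{t\to\infty}\|\pi(a_t)\pi(\ph)\|_{V_m\to V_m}=0 .
\end{equation}

Fix $u\in\mathcal U_m$. For $g\in Q$, the Poincar\'e--Birkhoff--Witt
theorem expresses $\Ad_gu$ as a linear combination of products
$Z^\beta u'$ with coefficients depending smoothly on $g$. Here
$Z^\beta$ is a monomial of order at most $m$ in root vectors from
$\mathfrak v$, and $u'\in\mathcal U(\fq)$. Integrating by parts over $Q$
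removes $u'$. So there are $\ph_\beta\in C_c^\infty(Q)$ such that
$$
\pi(\ph)(uv)=\textstyle\sum_\beta Z^\beta\pi(\ph_\beta)v\qquad\text{for all }v\in V .
$$
For $\beta\ne0$, the map $\Ad(a_t)$ multiplies $Z^\beta$ by a positive
number which is at most $e^{-t}$. Since $\pi$ is uniformly bounded,
these terms contribute $O(e^{-t})$ to \eqref{small}. It remains to show
that $\pi(a_t)\pi(\ph_0)$ tends to zero in norm as an operator from $V$
to $V_1$.

Let $\chi\in C_c^\infty(\exp\mathfrak v)$ have integral one.
Multiplication is a diffeomorphism from $\exp\mathfrak v\times Q$ onto
an open subset of $G$, so $\psi':=\chi*\ph_0\in C_c^\infty(G)$. Let
$\psi\in C_c^\infty(G)$ be nonnegative with integral one, and supported
in the exponential of the ball of radius $\varepsilon$. Then
\begin{align*}
\pi(a_t)\pi(\ph_0)={}&\pi(a_t)(\id-\pi(\chi))\pi(\ph_0)
+(\id-\pi(\psi))\pi(a_t)\pi(\psi')\\
&+\pi(\psi)\pi(a_t)\pi(\psi').
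\end{align*}
We estimate the three terms as operators from $V$ to $V_1$. By
\eqref{int}, $\id-\pi(\chi)=\sum Z_iB_i$ with root vectors
$Z_i\in\mathfrak v$ and bounded operators $B_i$ on $V$. So the first
term is $O(e^{-t})$. Again by \eqref{int}, the second term is
$O(\varepsilon)$, uniformly in $t$. For fixed $\psi$, the third term
tends to zero because $\pi$ has decay. Since $\varepsilon$ is
arbitrary, \eqref{small} follows.

Now take $\ph$ as in \eqref{smooth} and put $T:=R(a_t)R(\ph)$. With
respect to a basis of $\La^*\fq^*$, the operator $R(\ph)$ is a matrix
with entries of the form $\pi(\ph')$ for $\ph'\in C_c^\infty(Q)$. The
coadjoint action of $a_t$ on $\La^*\fq^*$ is bounded for $t\ge0$. So
given $m\ge1$, by \eqref{small} we can choose $t$ such that $T$ has norm
less than one on $C_m$. The operator $T$ commutes with $d$. By
\eqref{cartan} and \eqref{smooth}, $\id-T=dh_T+h_Td$ with
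$h_T:=-R(a_t)h_\ph-h_{tH}$. Since $d:C_m\to C_{m+1}$ is continuous,
$\sum_{n\ge0}T^n$ commutes with $d$ on $C_{m-1}$. Hence
$h_T\sum_{n\ge0}T^n$ is a homotopy of level $m$ in all degrees.
\end{proof}

\subsection{Vanishing for representations with decay}\label{4.2}
The complexes $C(\fq_I)$ are exactly the quotients of $C(\fg)$ defined
by the faces of the cone of weights. Putting them together, we obtain

\begin{thm*}
Let $G$ be a connected semisimple Lie group with finite center and real
rank $r\ge1$. Let $V$ be a uniformly bounded Banach representation of
$G$ which has decay. Then $H^j_c(G,V)=0$ for $j<r$, and $H^r_c(G,V)$ is
Hausdorff.
\end{thm*}
\begin{proof}
We apply Theorem \ref{3.1} to $C=C(\fg)$ and
$\Sigma:=\{\mu:\mu_i>0\text{ for all }i\}$. By Lemma \ref{3.2} and
Proposition \ref{2.4}, it suffices to show that $C/C^\Sigma$ is
contractible.

For $I\subset\{1,\dots,r\}$ let $C^{(I)}$ be the sum of those $C^\mu$
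for which $\mu$ has support exactly $I$. The differential can only
enlarge supports, so its support preserving part makes $C^{(I)}$ a
complex. Filtering $C/C^\Sigma$ by the size of the support, we get the
complexes $C^{(I)}$ for proper subsets $I$ as the graded pieces. We
show by induction on $|I|$ that these are contractible.

Restriction of forms to $\fq_I$ kills precisely those $C^\mu$ for which
the support of $\mu$ is not contained in $I$. So it identifies
$C(\fq_I)$ with $\oplus_{J\subset I}C^{(J)}$, and $C^{(I)}$ is a
subcomplex of $C(\fq_I)$. The quotient is filtered by the complexes
$C^{(J)}$ with $J\subsetneq I$. It is therefore contractible by
induction and part (1) of Lemma \ref{2.3}. Since $C(\fq_I)$ is
contractible by Proposition \ref{4.1}, part (2) of that Lemma shows
that $C^{(I)}$ is contractible.
\end{proof}

\subsection{Super--reflexive spaces}\label{4.3}
A Banach space is \textit{super--reflexive} if its ultrapowers are
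reflexive. This is equivalent to having an equivalent uniformly convex
norm. For a uniformly bounded representation, such a norm can be chosen
to be invariant, see \cite[Section 2]{BFGM}. A group has \textit{almost
invariant vectors} if there are unit vectors $v_n$ such that
$\pi(g)v_n-v_n\to0$ uniformly on compact sets.

We will use a theorem of Veech \cite{Ve}: a weakly almost periodic
function on a connected noncompact simple Lie group with finite center
has a limit at infinity. It applies to matrix coefficients of isometric
representations on reflexive spaces.

\begin{prop*}
Let $\pi$ be an isometric representation of $G$ on a super--reflexive
space $V$. If no noncompact simple factor of $G$ has almost invariant
vectors in $V$, then $\pi$ has decay.
\end{prop*}
\begin{proof}
Suppose that decay fails for $H$, $\psi_0$ and $\psi'$. Then there are
$t_n\to\infty$, unit vectors $v_n$ and $\varepsilon>0$ such that the
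bounded sequence $y_n:=\pi(\exp t_nH)\pi(\psi')v_n$ satisfies
$\|\pi(\psi_0)y_n\|\ge\varepsilon$. Choose a root $\alpha$ with
$\alpha(H)>0$. Its root space lies in a noncompact simple factor $G_1$,
and a nonzero root vector generates an unbounded one parameter subgroup
$U\subset G_1$. For $u\in U$, the conjugates $\exp(-t_nH)u\exp(t_nH)$
tend to the identity. Hence $\pi(u)y_n-y_n\to0$.

Let $\hat V$ be the ultrapower of $V$ for a free ultrafilter on
$\mathbb N$. The map
$$
\Phi:L^1(G)\to\hat V,\qquad \Phi(\psi):=(\pi(\psi)y_n)_n,
$$
is bounded and equivariant for left translations. So the closure $V'$
of its image is a reflexive space with a strongly continuous isometric
action of $G$, which we again denote by $\pi$. We have
$\pi(\psi)\Phi(\psi'')=\Phi(\psi*\psi'')$, and
$\Phi(\psi*\delta_u)=\Phi(\psi)$ for the point mass $\delta_u$ at
$u\in U$.

Let $(\psi_k)$ be an approximate identity, and let $z\in V'$ be a weak
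cluster point of the vectors $\Phi(\psi_k)$. Then
$\pi(\psi)z=\Phi(\psi)$ for all $\psi$. It follows that
$\pi(\psi)\pi(u)z=\pi(\psi)z$ for all $\psi$, so $z$ is fixed by $U$.
Thus each matrix coefficient $g\mapsto\langle\pi(g)z,z^*\rangle$ on
$G_1$ is constant along the unbounded sets $gU$. By Veech's theorem it
is constant, so $z$ is fixed by $G_1$.

Since $G_1$ is normal, it also fixes $\pi(\psi_0)z=\Phi(\psi_0)$. This
vector is represented by $x_n:=\pi(\psi_0)y_n$. The maps
$g\mapsto\pi(g)x_n$ are equicontinuous and $\|x_n\|\ge\varepsilon$.
Hence a subsequence of the normalized $x_n$ is almost invariant for
$G_1$, which is a contradiction.
\end{proof}

\subsection{Simple groups and their lattices}\label{4.4}
In higher rank, the assumption of Proposition \ref{4.3} is supplied by
the main result of \cite{LS}, which builds on \cite{Op}. It says that
every continuous affine isometric action of a connected simple Lie
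group with finite center and real rank at least two on a uniformly
convex Banach space has a fixed point.

\begin{thm*}
Let $G$ be a connected simple Lie group with finite center and real
rank $r\ge2$, and let $V$ be a super--reflexive Banach space.

\noindent
(1) For any uniformly bounded representation of $G$ on $V$ with
$V^G=0$, we have $H^j_c(G,V)=0$ for $j<r$, and $H^r_c(G,V)$ is
Hausdorff.

\noindent
(2) Let $\Gamma\subset G$ be a cocompact lattice. For any uniformly
bounded representation of $\Gamma$ on $V$ with $V^\Gamma=0$, we have
$H^j(\Gamma,V)=0$ for $j<r$.
\end{thm*}
\begin{proof}
We may assume that the norm is invariant and uniformly convex.

(1) The fixed point theorem says that $H^1_c(G,V)=0$. Since $V^G=0$,
the coboundary map is a continuous bijection from $V$ onto the
Fr\'echet space of $1$--cocycles. By the open mapping theorem, there
are no almost invariant vectors. Now apply Proposition \ref{4.3} and
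Theorem \ref{4.2}.

(2) The induced representation of $G$ on $L^2(G/\Gamma,V)$ is
isometric, the space is uniformly convex, and its invariant vectors are
identified with $V^\Gamma=0$. By Shapiro's lemma \cite{Bl}, its
continuous cohomology is $H^*(\Gamma,V)$. So the result follows from
(1).
\end{proof}

The range of degrees in (1) cannot be improved. Indeed,
$H^*_c(G,L^p(G))$ is the $L^p$--cohomology of $G/K$ by \cite{BR1}, and
this is nonzero in degree $r$ for large $p$ by \cite{BR2}.

\end{document}
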